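\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathbf 1}

\begin{document}
\title[Convexity and rigidity of the Mabuchi functional]{Convexity and rigidity of the Mabuchi functional in big cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mabuchi functional of any big cohomology class is convex along all finite energy geodesics, and we settle the equality case at the minimum: a geodesic joining two minimizers is generated by a flow of bimeromorphic maps. The main step is to show that every minimizer is a smooth K\"ahler metric of constant scalar curvature on the ample locus. We also prove that a minimizer exists as soon as some minimizing sequence has bounded entropy.
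\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n\geq2$. In a K\"ahler class, the metrics of constant scalar curvature (cscK) are the critical points of the Mabuchi functional $\cM$. Berman and Berndtsson \cite{BB} showed that $\cM$ is convex along weak geodesics, and that two cohomologous cscK metrics differ by an automorphism. Berman, Darvas and Lu \cite{BDL17} extended the convexity to the finite energy space. Chen and Cheng \cite{CC} proved that the minimizers in this space are smooth, and that they exist when $\cM$ is proper.

Now let $\{\theta\}$ be a class which is only big. If it is also nef, convexity is due to Di Nezza and Lu \cite{DNL}. In general, Di Nezza, Trapani and Trusiani \cite[Theorem 1.1]{DTT} proved that
\begin{equation}\label{DTT}
\cM(u_t)\leq(1-t)\cM(u_0)+t\cM(u_1)+\frac{n\|u_0-u_1\|_\infty}{2\operatorname{Vol}(\theta)}\,H
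\end{equation}
along geodesics whose endpoints have minimal singularities. Here $H$ is the infimum of $\liminf_k\{\eta_k\}^{n-1}\cdot K_{Y_k/X}$ over the monotone Fujita approximations $(Y_k,\eta_k)$ of $\{\theta\}$. Trusiani \cite{Tru1,Tru2} has since constructed Fujita approximations for which this limit vanishes, using Tosatti's orthogonality theorem \cite{Tos} in the transcendental case. The resulting removal of the error term in \eqref{DTT} is announced in \cite{Tru2}.

These results do not address the equality case, nor the regularity or uniqueness of minimizers. Related questions have been treated in special settings. Liu \cite{Liu} constructs a cscK minimizer on a polarized klt variety when $\cM$ is coercive. Guyett and McGowan \cite{GM} study regularity for the Monge-Amp\`ere equation in big classes. Li, Sun, Wang and Zhou \cite{LSWZ} study uniqueness of twisted K\"ahler-Einstein currents.

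\smallskip

In this paper the class is an arbitrary big class, and the potentials need not have minimal singularities. Normalize $\operatorname{Vol}(\theta)=\int_X\omega^n=1$. For $u\in\cE^1(X,\theta)$, let $\Ent(u)$ be the entropy of $\theta_u^n$ relative to $\omega^n$. If it is finite, set
\[
\cM(u):=\Ent(u)+\bar S\,E(u)-E_{\Ric(\omega)}(u),\qquad \bar S:=n\int_X\Ric(\omega)\wedge\theta_{V_\theta}^{n-1},
\]
and set $\cM(u)=+\infty$ otherwise. The energies are defined in Section \ref{s:pre}, and they are finite by Lemma \ref{tail}. On potentials with minimal singularities this is the functional of \cite{DTT}, up to a constant. Our main result is the following.

\begin{thm}\label{main}
Let $\{\theta\}$ be big and let $(u_t)_{t\in[0,1]}$ be the weak geodesic joining $u_0,u_1\in\cE^1(X,\theta)$.
\begin{itemize}
\item[(i)] The function $t\mapsto\cM(u_t)$ is convex. Moreover $\Ent(u_t)\leq C(1+\Ent(u_0)+\Ent(u_1))$, where $C$ depends only on $X,\omega,\theta$.
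\item[(ii)] Assume that $u_0$ and $u_1$ minimize $\cM$. Then the geodesic is smooth on $\Amp(\theta)\times(0,1)$, and $\xi:=-\nabla^{1,0}_{\theta_{u_t}}\dot u_t$ is a holomorphic vector field on $\Amp(\theta)$, independent of $t$ and meromorphic on $X$. The time one flow of $\operatorname{Re}\xi$ is a bimeromorphic map $G:X\dashrightarrow X$, and $G^*\theta_{u_1}=\theta_{u_0}$ on a Zariski open set.
\end{itemize}
\end{thm}

In (ii) it would not suffice to assume that $\cM(u_t)$ is affine, even in a K\"ahler class \cite{Ber19}. Automorphisms would not suffice either. Indeed, the blow-up of $\mathbb P^2$ at four general points has a finite automorphism group, while every Fubini-Study metric pulls back to a minimizer.

\begin{cor}\label{uniq}
If the group of bimeromorphic self-maps of $X$ is at most countable, for instance if $X$ is of general type, then in every big class $\cM$ has at most one minimizer, up to constants.
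\end{cor}

Part (ii) rests on the next theorem, which extends the results of Chen and Cheng to big classes.

\begin{thm}\label{reg}
Let $\{\theta\}$ be big.
\begin{itemize}
\item[(i)] If $u$ minimizes $\cM$, then $\theta_u$ is a smooth K\"ahler metric of scalar curvature $\bar S$ on $\Amp(\theta)$.
\item[(ii)] $\cM$ has a minimizer if and only if it has a minimizing sequence with bounded entropy.
\end{itemize}
\end{thm}

The proof has three steps. We first construct Fujita approximations whose K\"ahler forms have poles of uniformly bounded order along the non-K\"ahler locus. We then replace the energy part of $\cM$ by a difference quotient of Monge-Amp\`ere energies in two nearby classes, following the description of $\cM$ by Boucksom and Jonsson \cite{BJ}; see \cite{Ber13,DZ} for related functionals. Local minimizers of the new functional solve a pair of second order equations and are smooth. We adapt the estimates of \cite{CC} to this pair. Finally, the geodesic between two minimizers is smooth on the ample locus, and orthogonality rules out a boundary term in the second variation of $\cM$.

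\section{Preliminaries}\label{s:pre}

We take $dd^c=\frac i{2\pi}\partial\bar\partial$ and write $\Delta_h=\tr_hdd^c$, $|\partial f|_h^2=h^{i\bar j}f_if_{\bar j}$ and $\kappa:=-\Ric(\omega)$. Products of currents are non-pluripolar \cite{BEGZ}. The notation $u\preceq v$ means $u\leq v+O(1)$, and $u\simeq v$ means that $u-v$ is bounded.

\subsection{The ample locus}
Set $\Omega=\Amp(\theta)$ and $Z=X\setminus\Omega$. By \cite{Dem,Bou} there is a K\"ahler current $\theta_\psi$, smooth on $\Omega$, with analytic singularities given by a coherent ideal $\mathfrak a$ whose zero set is $Z$. We take $\psi\leq-1$, and fix $a>0$ and $0<\delta<1/4$ such that
\[
\theta+\lambda\, dd^c\psi\geq a\omega\qquad\text{for }1-4\delta\leq\lambda\leq1.
\]
Patching the functions $\sum|f_i|^2$, where the $f_i$ are local generators of $\mathfrak a$, gives a smooth function $e^\ell$ on $X$ with $\ell\leq-1$, $\psi=c_0\ell+O(1)$ and $|\nabla^j\ell|\leq C_je^{-j\ell}$.

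Tosatti's theorem (\cite{Tos}, see also \cite[\S2.5]{Tru2}) says that a big class $\alpha$ on a compact K\"ahler manifold satisfies $\langle\alpha^{n-1}\rangle\cdot\alpha=\operatorname{Vol}(\alpha)$, and $\langle\alpha^{n-1}\rangle\cdot D=0$ for each prime divisor $D$ in its non-K\"ahler locus. On a resolution of $\mathfrak a$, the pull-back of $\theta_\psi$ is a combination of such divisors plus a current with bounded potentials. Hence
\begin{equation}\label{orth}
\int_X\theta_\psi\wedge\theta_{V_\theta}^{n-1}=\int_X\theta\wedge\theta_{V_\theta}^{n-1}=1.
\end{equation}

\subsection{Model potentials and energies}
We refer to \cite{DDL6} for model potentials $\phi$ and the classes $\cE(X,\theta,\phi)$. We use the comparison and domination principles, integration by parts, and the solution of Monge-Amp\`ere equations in these classes.

By the \emph{convergence theorem} we mean the following case of \cite[Theorem 2.6]{DDL6}. Suppose that $n$ sequences of $\theta$-psh functions converge in capacity to elements of $\cE(X,\theta)$. Then their mixed Monge-Amp\`ere measures converge weakly, even after multiplication by uniformly bounded quasi-continuous functions converging in capacity. One factor may be replaced by a fixed closed positive current $T$ in a big class.

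For such a $T$ and for $u\simeq\phi$, set
\[
E^\phi(u)=\frac1{n+1}\sum_{j=0}^n\int_X(u-\phi)\,\theta_u^j\wedge\theta_\phi^{n-j},\qquad
E_T^\phi(u)=\sum_{j=0}^{n-1}\int_X(u-\phi)\,T\wedge\theta_u^j\wedge\theta_\phi^{n-1-j}.
\]
These functionals are increasing, and extend to $\cE(X,\theta,\phi)$ as limits along $\max(u,\phi-L)$, $L\to\infty$. We omit $\phi$ when $\phi=V_\theta$. We define $E^\phi_\kappa$ by writing $\kappa$ as a difference of K\"ahler forms. Integration by parts gives
\begin{equation}\label{conc}
E_T^\phi(w)-E_T^\phi(u)=\sum_{j=0}^{n-1}\int_X(w-u)\,T\wedge\theta_w^j\wedge\theta_u^{n-1-j}\leq n\int_X(w-u)\,T\wedge\theta_u^{n-1},
\end{equation}
and likewise $E^\phi(w)-E^\phi(u)\leq\int(w-u)\theta_u^n$.

Let $p\leq v\leq\phi$ lie in $\cE(X,\theta,\phi)$. Since $\{p<\phi-2s\}\subset\{p<\frac{v+\phi}2-s\}\subset\{p<\phi-s\}$, the comparison principle and an integration over $s\geq L\geq0$ give
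\begin{equation}\label{fund}
\int_X(\phi-p-2L)_+\,T\wedge\theta_v^{n-1}\leq2^n\int_X(\phi-p-L)_+\,T\wedge\theta_p^{n-1}.
\end{equation}
If the right-hand side is finite, this controls the truncation errors. In that case $E^\phi_T$ is finite, and \eqref{conc} holds, for all potentials in $\cE(X,\theta,\phi)$ less singular than $p$.

\subsection{Plurisubharmonic geodesics}
We use the following facts from \cite{BBGZ,DDL1,DDL3}. Convergence in $(\cE^1(X,\theta),d_1)$ amounts to $L^1$ convergence together with convergence of $E$, and it implies convergence in capacity. The rooftop envelope $p=P_\theta(u_0,u_1)$ belongs to $\cE^1(X,\theta)$, depends $d_1$-continuously on $(u_0,u_1)$, and satisfies
\begin{equation}\label{roof}
\theta_p^n\leq\id_{\{p=u_0\}}\theta_{u_0}^n+\id_{\{p=u_1\}}\theta_{u_1}^n.
\end{equation}
The geodesic $u_t$ is convex in $t$ and lies above $p$. It solves the homogeneous Monge-Amp\`ere equation wherever it is locally bounded, and $E(u_t)$ is affine. If $v_t$ is a second geodesic, comparison with the geodesic joining $P_\theta(u_0,v_0)$ and $P_\theta(u_1,v_1)$ gives $d_1(u_t,v_t)\leq(1-t)d_1(u_0,v_0)+td_1(u_1,v_1)$.

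\section{Fujita approximations with poles of bounded order}

We begin with a weak modulus of continuity for $V_\theta$. The argument is a variant of those in \cite{BD,DDG}.

\begin{lemma}\label{mod}
There is $C>0$ such that $V_\theta(y)\leq V_\theta(x)+C$ whenever $x\in\Omega$ and $d(x,y)\leq e^{C\psi(x)}$.
\end{lemma}

\begin{proof}
For $0<s\ll r_0\ll1$ set
\[
W_s(x)=\inf_{0<r<r_0}\Big(\sup_{B(x,r)}V_\theta+r-s\log r\Big).
\]
The bracket increases for $r\geq s$, so only $r\leq s$ matters, and $W_s\leq1$. In a chart where $\theta=dd^cf$, the same formula with $V_\theta+f$ and Euclidean balls defines a psh function, by Kiselman's minimum principle. Multiplying $r\leq s$ by a fixed factor changes $r-s\log r$ by $O(s)$, so this psh function equals $W_s+f+O(s)$.

We subtract $f$ and glue finitely many of these functions by a maximum, using cut-off functions of size $O(s)$. The result is a $(\theta+C_1s\omega)$-psh function $W_s'=W_s+O(s)$. For $\lambda=C_1s/a$, the function $(1-\lambda)W'_s+\lambda\psi$ is $\theta$-psh and uniformly bounded above, so it lies below $V_\theta+C$. Thus $W_s\leq V_\theta+C+Cs|\psi|$.

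Take $s=s_0/|\psi(x)|$ with $s_0$ small and fixed. Then for some $r\leq s$,
\[
\Big(\sup_{B(x,r)}V_\theta-V_\theta(x)\Big)+s\log(1/r)\leq C.
\]
Both terms are non-negative, and the lemma follows.
\end{proof}

\begin{prop}\label{fuj}
There are modifications $\pi_k:Y_k\to X$ which are isomorphisms over $\Omega$, K\"ahler forms $\eta_k$ on $Y_k$, effective $\mathbb R$-divisors $D_k$ lying over $Z$, and $\theta$-psh functions $\psi_k$ with $\pi_k^*\theta_{\psi_k}=\eta_k+[D_k]$, such that:
\begin{itemize}
\item[(i)] $(1-3\delta)\psi\preceq\psi_k\simeq\phi_k:=P_\theta[\psi_k]$, $\ \phi_k\nearrow V_\theta$, and $\frac12\leq m_k:=\int\eta_k^n\to1$;
\item[(ii)] $\eta_k\leq C_ke^{-N_0\psi}\omega$ on $\Omega$, with $N_0$ independent of $k$;
\item[(iii)] $\{\eta_k\}^{n-1}\cdot K_{Y_k/X}\to0$. In particular $H=0$ in \eqref{DTT}.
\end{itemize}
\end{prop}

Approximations satisfying (iii) were first obtained by Trusiani \cite[Theorem B]{Tru2}, also from the multiplier ideals of $V_\theta$. We need the stronger property (ii).

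\begin{proof}
\textbf{Step 1: The modification.} Let $\pi:Y\to X$ be the functorial principalization \cite{Wlo} of $\mathfrak a\cdot\mathcal J(pV_\theta)$, $p\in\mathbb N$. It is a sequence of blow-ups with smooth centers over $Z$, and it commutes with local isomorphisms.

Let $\xi$ be a local holomorphic vector field with coefficients in $\mathfrak a^q$, $q\geq2$. Its flow $\Phi_t$ preserves $\mathfrak a$, changes $\ell$ by a bounded amount, and moves $x$ by $O(|t|e^{q\ell(x)/2})$. Fix $q$ large, independently of $p$. Lemma \ref{mod}, applied at $x$ and at $\Phi_t(x)$, shows that $V_\theta\circ\Phi_t-V_\theta$ is bounded for small $t$. Hence $\Phi_t$ preserves $\mathcal J(pV_\theta)$.

By functoriality, $\xi$ is tangent to the first center and lifts to the first blow-up. Inductively it lifts holomorphically to $Y$ (compare \cite[\S4]{GKK}). So $\xi$ has locally bounded length for any K\"ahler form $\eta$ on $Y$. Taking $\xi=f\,\partial/\partial z_i$ with $f\in\mathfrak a^q$, we get $\eta\leq C_\eta e^{-q\ell}\omega$, which is (ii).

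\textbf{Step 2: The potentials.} Let $B$ be the divisorial part of $\pi^*\theta_\psi$. Its support is $\pi^{-1}(Z)$. Fix $0<t<\delta/2$. For $p$ large, \cite{Dem} provides $\varphi\succeq V_\theta$ with analytic singularities of type $(\mathcal J(pV_\theta),1/p)$ and $\theta_\varphi\geq-ta\omega/2$. For $\psi'=(1-t)\varphi+t\psi$ we have $\pi^*\theta_{\psi'}=S+[D']$, where $S\geq ta\pi^*\omega/2$ has bounded potentials. By monotonicity of masses, $\{S\}^n\geq(1-t)^n$.

There is an effective exceptional divisor $D''$ such that $\{S\}-s\{D''\}$ contains a K\"ahler form $\eta$ for all small $s>0$. Choose $s$ with $sD''\leq tB$ and $\int\eta^n\geq(1-2t)^n$, and write $\eta+[D'+sD'']=\pi^*\theta_{\psi''}$. Then
\[
(1-3\delta)\psi\preceq V_\theta+2t\psi\preceq\psi''\preceq V_\theta+t'\psi
\]
for small $t'>0$. The last relation holds because $D'-t'B$ is effective and $\{\eta\}+t'\{B\}$ is K\"ahler.

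Letting $t=t_k$ decrease to $0$ fast enough, we obtain $\psi_k\preceq\psi_{k+1}$ with $m_k\to1$. As in \cite[\S\S4.1--4.2]{DTT}, $\phi_k\simeq\psi_k$, and the increasing limit of the $\phi_k$ is a model potential of full mass. This limit is $V_\theta$, which proves (i).

\textbf{Step 3: The discrepancies.} Taking $n$-th powers in (ii) gives $0\leq K_{Y_k/X}\leq nN_0B$. Moreover
\[
\{\eta_k\}^{n-1}\cdot B=\int_X\theta\wedge\theta_{\phi_k}^{n-1}-\int_X\theta_\psi\wedge\theta_{\phi_k}^{n-1},
\]
which tends to $0$ by the convergence theorem and \eqref{orth}.
\end{proof}

\section{Entropy and convexity}

\subsection{Continuity of the energies}
Set $\phi_\infty=V_\theta$ and $m_\infty=1$. We write $\Ent(\mu|\nu)=\int\log(d\mu/d\nu)\,d\mu$ and $\Ent(\mu)=\Ent(\mu|\omega^n)$. By Skoda's uniform integrability theorem,
\begin{equation}\label{skoda}
\int_X|v|\,d\mu\leq C(1+\Ent(\mu))
\end{equation}
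for every probability measure $\mu$ and every $\theta$-psh $v$ with $\sup v=0$.

\begin{lemma}\label{tail}
Let $\phi=\phi_k$ with $k\leq\infty$, and let $u\in\cE(X,\theta,\phi)$, $u\leq\phi$, have finite entropy. Let $w$ be $\theta$-psh with $\phi-L\leq w\leq\phi$. Set $\psi^R=\max(\psi,\phi-R)$ for $0<R\leq\infty$. Then
\[
\int_X(w-u)_+\,\theta_{\psi^R}\wedge\theta_u^{n-1}\leq\int_{\{u\leq w\}}(w-u+L+|\psi|)\,\theta_u^n.
\]
In particular $E^\phi_T(u)$ is finite when $T\leq C\theta_\psi$, and so is $E^\phi_\kappa(u)$.
\end{lemma}

\begin{proof}
Assume first that $u\simeq\phi$ and $R<\infty$. The signed measure $\lambda=(\theta_{\max(u,w)}-\theta_u)\wedge\theta_u^{n-1}$ has total mass zero and vanishes on $\{u>w\}$. The comparison principle gives $\int(w-u)\,d\lambda\leq0$. Integrating by parts, and using $\psi^R-w-L\leq0$, we get
\begin{align*}
\int(w-u)_+(\theta_{\psi^R}-\theta_u)\wedge\theta_u^{n-1}&=\int(\psi^R-u)\,d\lambda\\
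&\leq\int(\psi^R-w-L)\,d\lambda\leq\int_{\{u\leq w\}}(L+\phi-\psi^R)\,\theta_u^n.
\end{align*}
In general we apply this to $\max(u,\phi-L')$ and let $L'\to\infty$. This is possible because $\theta_u^n(\{u\leq\phi-L'\})=o(1/L')$ by \eqref{skoda}. Finally $\phi-\psi^R\leq|\psi|$, and we let $R\to\infty$ by plurifine locality.
\end{proof}

\begin{lemma}\label{Epsi}
There is a constant $c$ such that every $u\in\cE(X,\theta)$ of finite entropy satisfies
\[
E_{\theta_\psi}(u)=(n+1)E(u)+\int_X(\psi-u)\,\theta_u^n+c.
\]
\end{lemma}

\begin{proof}
For $R<\infty$, integration by parts and truncation give this identity with $\psi^R$ in place of $\psi$, and with the constant $\int(V_\theta-\psi^R)\theta_{V_\theta}^n$. The right-hand side converges as $R\to\infty$, since $\theta_{V_\theta}^n$ has bounded density \cite{DDL1}. It remains to see that $E_{\theta_{\psi^R}}(u)\to E_{\theta_\psi}(u)$.

By \eqref{conc} and Lemma \ref{tail}, truncating $u$ at level $L$ changes these energies by an amount that tends to $0$ uniformly in $R\leq\infty$. So we may assume $u\simeq V_\theta$. The measures $\theta_{\psi^R}\wedge\theta_u^j\wedge\theta_{V_\theta}^{n-1-j}$ have mass $1$, including for $R=\infty$ by \eqref{orth}. By plurifine locality they converge in total variation.
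\end{proof}

For a probability measure $\mu$ of finite entropy and $k\leq\infty$, let $u_{k,\mu}\in\cE(X,\theta,\phi_k)$ solve $\theta_u^n=m_k\mu$ with $\sup u=0$. Set
\[
J_k(\mu)=\frac1{m_k}\Big(E^{\phi_k}_\kappa(u_{k,\mu})+\bar S_kE^{\phi_k}(u_{k,\mu})\Big),\qquad\bar S_k=-\frac n{m_k}\int_X\kappa\wedge\theta_{\phi_k}^{n-1}.
\]
Then $\bar S_k\to\bar S$, and $\cM(u)=\Ent(u)+J_\infty(\theta_u^n)$.

\begin{prop}\label{cont}
Let $k_j\to\infty$ in $\mathbb N\cup\{\infty\}$, and let $\mu_j\to\mu$ weakly with bounded entropy. Then $u_j:=u_{k_j,\mu_j}\to u_{\infty,\mu}$ in $L^1$, and $E^{\phi_{k_j}}(u_j)\to E(u_{\infty,\mu})$. If moreover $\psi$ is uniformly integrable with respect to the $\mu_j$, then $J_{k_j}(\mu_j)\to J_\infty(\mu)$.
\end{prop}

\begin{proof}
We may assume that $k_j$ is non-decreasing and that $u_j\to u$ in $L^1$. We write $\phi_j,m_j$ for $\phi_{k_j},m_{k_j}$.

\textbf{Step 1: The tails.} For $L$ large let $A=\{u_j<\phi_j-L\}$. By \eqref{skoda}, $\mu_j(A)\leq C/L$. Choose $v_j\in\cE(X,\theta,\phi_j)$ with $\sup v_j=0$ and $\theta_{v_j}^n\geq(L/C)\id_A\theta_{u_j}^n$. Set $\lambda=2(C/L)^{1/n}$ and $w=(1-\lambda)\phi_j+\lambda v_j-L$.

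Then $\{u_j<w\}\subset A$, and $\theta_w^n\geq2^n\theta_{u_j}^n$ on $A$. The comparison and domination principles give $u_j\geq w$. Hence, by \eqref{skoda},
\begin{equation}\label{ui}
\int_X(\phi_j-u_j-L)_+\,d\mu_j\leq CL^{-1/n}.
\end{equation}
In the limit, $u\geq(1-\lambda)V_\theta+\lambda v-L$ for some $\theta$-psh $v$. As $\lambda$ is arbitrarily small, $u\in\cE(X,\theta)$.

\textbf{Step 2: The limit.} The functions $p_j=P_\theta[\phi_j](u)\in\cE(X,\theta,\phi_j)$ increase to $u$ almost everywhere \cite[\S4.3]{DTT}. Since the entropies are bounded, there are $\e_j\to0$ with $\mu_j(\{u_j\leq p_j-\e_j\})\to0$.

The functions $\max(u_j,p_j-\e_j)$ lie between $p_j-\e_j$ and $(\sup_{i\geq j}u_i)^*$, so they converge to $u$ in capacity. By plurifine locality, their Monge-Amp\`ere measures differ from $m_j\mu_j$ by $o(1)$ in total variation. Thus $\theta_u^n=\mu$, that is, $u=u_{\infty,\mu}$.

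\textbf{Step 3: The energies.} Let $w_j=\max(p_j-\e_j,\phi_j-L)$. By the convergence theorem, the energies of $\max(u_j,w_j)$ converge to those of $\max(u,V_\theta-L)$. By \eqref{conc} and Lemma \ref{tail}, replacing $u_j$ by $\max(u_j,w_j)$ changes $E^{\phi_j}$ and $E_\kappa^{\phi_j}$ by at most
\[
\int_{\{u_j\leq w_j\}}(\phi_j-u_j)\,d\mu_j\qquad\text{and}\qquad C\int_{\{u_j\leq w_j\}}(\phi_j-u_j+L+|\psi|)\,d\mu_j
\]
respectively. Let $j\to\infty$ and then $L\to\infty$. By \eqref{ui} the first integral tends to $0$, and so does the second if $\psi$ is uniformly integrable.
\end{proof}

Suppose that $\theta_u^n=f\omega^n$ has finite entropy. Let $u^{(j)}$ have Monge-Amp\`ere measure $c_j\min(f,j)\omega^n$, with $c_j\to1$, and the same supremum as $u$. These potentials have minimal singularities \cite{BEGZ}, and Proposition \ref{cont} gives
\begin{equation}\label{dens}
d_1(u^{(j)},u)\to0,\qquad\cM(u^{(j)})\to\cM(u).
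\end{equation}

\subsection{Convexity along finite energy geodesics}

\begin{proof}[Proof of Theorem \ref{main}(i)]
A subsegment of a geodesic is a geodesic. So it suffices to compare $u_t$ with $u_0$ and $u_1$, which we may assume to have finite entropy and supremum $0$. Let $u_t^j$ be the geodesic joining $u_0^{(j)}$ and $u_1^{(j)}$. Then $u_t^j\to u_t$ for $d_1$. By \eqref{DTT} and Proposition \ref{fuj},
\[
\cM(u^j_t)\leq(1-t)\cM(u_0^{(j)})+t\cM(u_1^{(j)}).
\]

Let $p^j=P_\theta(u_0^{(j)},u_1^{(j)})$, which converges to $p=P_\theta(u_0,u_1)$. We have $p^j\leq u^j_t\leq V_\theta$, and $\theta_{p^j}^n\leq2(\theta_{u_0}^n+\theta_{u_1}^n)$ for large $j$. By \eqref{conc}, \eqref{fund} and Lemma \ref{tail},
\[
\big|E_\kappa(\max(u_t^j,V_\theta-2L))-E_\kappa(u_t^j)\big|\leq C\int_{\{p^j\leq V_\theta-L\}}(V_\theta-p^j+|\psi|)\,\theta_{p^j}^n,
\]
and the same holds for $u_t$ and $p$. By \eqref{ui}, the right-hand side tends to $0$ as $L\to\infty$, uniformly in $j$. The convergence theorem then gives $E_\kappa(u_t^j)\to E_\kappa(u_t)$. Convexity follows from \eqref{dens} and the lower semicontinuity of the entropy.

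Taking $L=0$ and using \eqref{roof} and \eqref{skoda}, we see that $|E_\kappa(u_t)|$ and $|E(u_t)|$ are at most $C(1+\Ent(u_0)+\Ent(u_1))$. Together with convexity, this gives the entropy bound.
\end{proof}

\subsection{Existence of minimizers}
Proposition \ref{cont} does not give the continuity of $J_\infty$ under an entropy bound alone. The next proof shows that a loss in the limit could be transplanted onto a near-minimizer.

\begin{proof}[Proof of Theorem \ref{reg}(ii)]
One implication is trivial. Let $u_j$ be a minimizing sequence with bounded entropy, $\sup u_j=0$ and $\theta_{u_j}^n=f_j\omega^n$. By Lemma \ref{tail}, $\inf\cM>-\infty$. By Proposition \ref{cont} we may assume that $u_j\to u$ for $d_1$. Given $\e>0$, \eqref{dens} provides $v\simeq V_\theta$ with bounded density $g$ and $\cM(v)\leq\inf\cM+\e$.

Set $w_j=P_\theta(v,u_j+L)$, $w=P_\theta(v,u+L)$ and $J=\bar SE+E_\kappa$. Below, $o(1)$ refers to $j\to\infty$ followed by $L\to\infty$. For fixed $L$, the functions $w_j-u_j$ are uniformly bounded and $w_j\to w$ for $d_1$. The identity in \eqref{conc} and the convergence theorem give $J(w_j)-J(u_j)\to J(w)-J(u)$. By \eqref{roof}, $\theta_w^n\leq\theta_v^n+\id_{\{u+L\leq v\}}\theta_u^n$, so Proposition \ref{cont} gives $J(w)\to J(v)$ as $L\to\infty$. Thus
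\[
J(w_j)=J(v)+J(u_j)-J(u)+o(1).
\]

Let $A_j=\{u_j+L\leq v\}$. By \eqref{skoda}, $\int_{A_j}(1+f_j)\omega^n=O(1/L)$. The density $g_j$ of $\theta_{w_j}^n$ is at most $g+\id_{A_j}f_j$. On $A_j$ we therefore have $g_j\log g_j\leq f_j\log f_j+C(1+f_j)$. Off $A_j$ we have $g_j\leq g$, and the integral of $g-g_j$ there is $O(1/L)$. By lower semicontinuity of the entropy, $\int_{X\setminus A_j}f_j\log f_j\,\omega^n\geq\Ent(u)-o(1)$. Hence
\[
\Ent(w_j)\leq\Ent(v)+\Ent(u_j)-\Ent(u)+o(1).
\]
Adding the two estimates gives $\inf\cM\leq\cM(w_j)\leq\cM(v)+\cM(u_j)-\cM(u)+o(1)$. So $\cM(u)\leq\inf\cM+\e$.
\end{proof}

\section{Regularity of minimizers}

We prove the following quantitative form of Theorem \ref{reg}(i).

\begin{thm}\label{regq}
Let $u_*$ minimize $\cM$, with $\sup u_*=0$ and $\Ent(u_*)\leq\Lambda$. Then $\theta_{u_*}$ is a smooth K\"ahler metric of scalar curvature $\bar S$ on $\Omega$, and
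\[
u_*\geq(1-\delta)\psi-C,\qquad\big|\log(\theta_{u_*}^n/\omega^n)\big|\leq C|\psi|.
\]
The constant $C$, and the $C^m$ norms of $u_*$ on compact subsets of $\Omega$, are bounded in terms of $\Lambda$ and the background data.
\end{thm}

We set $\mu_*=\theta_{u_*}^n$. We shall twice use the theorem of Li, Li and Zhang \cite{LLZ}: given $0<\alpha<1$ there is $\alpha'<1$ such that every psh weak solution $\varphi\in C^{1,\alpha'}$ of $\det(\varphi_{i\bar j})=f$, with $0<f\in C^\alpha$, is locally $C^{2,\alpha}$, with interior estimates.

\subsection{An approximating system}
As in \cite{BDL20}, a small perturbation of the functional singles out the given minimizer.

\begin{prop}\label{sys}
There is a sequence of data $(k,\e,s,u,F,b)$, with $k\to\infty$, $\e,s\to0^+$ and $u,F,b\in C^\infty(\Omega)$, such that:
\begin{itemize}
\item[(i)] $\sup u=0$, the functions $u-\psi_k$ and $F$ are smooth on $Y_k$, and the forms $g=\theta_u$ and $h=g+\e((1-s)\kappa+dd^cF)$ extend from $\Omega$ to K\"ahler forms on $Y_k$ with
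\[
\frac{g^n}{\int g^n}=\frac{h^n}{\int h^n}=e^{F+b}\omega^n=:\mu;
\]
\item[(ii)] $\mu\to\mu_*$ in total variation;
\item[(iii)] $b\to0$ in $C^\infty_{\rm loc}(\Omega)$, while $b\leq C|\psi|$ and $\Delta_\omega b\geq-e^{-C\psi}$ for a constant $C$ depending only on the background data.
\end{itemize}
\end{prop}

\begin{proof}
We construct one set of data for each $0<\gamma<1/4$ and then let $\gamma\to0$.

\textbf{Step 1: The penalization.} By the dual formula for the entropy, there is $\beta_0\in C^\infty(X)$ with $\int e^{-\beta_0}\omega^n=1$ and $\Ent(\mu_*|e^{-\beta_0}\omega^n)<\gamma/2$. Since $\ell\in L^1(\mu_*)$, there is a smooth convex superlinear function $\Upsilon\geq0$, with bounded derivatives of each order $\geq2$, such that $\int\Upsilon(-\ell)\,d\mu_*<\gamma/2$. Set $\beta=\beta_0+\Upsilon(-\ell)$ and $\sigma=e^{-\beta}\omega^n$. Then $\sigma$ is smooth on $X$, has mass at most $1$, and $\Ent(\mu_*|\sigma)<\gamma$.

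Choose $s<\gamma$ so small that $s\beta\geq-1$, that $s\,dd^c\beta\leq e^{-3\ell}\omega$, and that $s\beta\to0$ in $C^\infty_{\rm loc}(\Omega)$ as $\gamma\to0$. On the compact set $\mathcal K=\{\Ent(\cdot|\sigma)\leq1\}$ of probability measures, the entropy is bounded and $\psi$ is uniformly integrable. By Proposition \ref{cont} we can fix $k>1/\gamma$ with $|J_k-J_\infty|\leq s\gamma$ on $\mathcal K$.

\textbf{Step 2: The difference quotient.} We work on $Y=Y_k$, write $\eta=\eta_k$, and omit pull-backs. For a K\"ahler form $\chi$ on $Y$, let $\mathrm{MA}_\chi$ and $\mathrm E_\chi$ be the Monge-Amp\`ere operator and energy, both normalized by the volume. Let $\mathrm E_\chi^*(\mu)=\sup_\varphi(\mathrm E_\chi(\varphi)-\int\varphi\,d\mu)$. For small $\e$ set
\[
\eta'=\eta+\e(1-s)\kappa,\qquad\nu_1=\omega^n+\e\eta^n,\qquad\nu_2=\sigma+\e\eta^n,
\]
\[
\mathcal G(\mu)=(1-s)\Ent(\mu|\nu_1)+s\Ent(\mu|\nu_2)+\e^{-1}\big(\mathrm E^*_{\eta'}(\mu)-\mathrm E_\eta^*(\mu)\big).
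\]
Up to a constant, $J_k$ is the $\kappa$-twisted energy of $(Y,\eta)$. By \cite[Theorem B and \S4]{BJ}, the last term of $\mathcal G$ converges to $(1-s)J_k+\mathrm{const}$ as $\e\to0$, uniformly on sets of bounded energy. Sets of bounded entropy relative to $\eta^n$ are strongly compact \cite[Theorem 2.17]{BBEGZ}, so all these energies are bounded and weakly continuous on them.

Thus $\mathcal G$ has a minimizer $\mu_\e$ on $\{\Ent(\cdot|\nu_2)\leq1\}$, a set which contains $\mu_*$. Along a subsequence, let $\mu_\e\to\mu_0$ and $\Ent(\mu_\e|\nu_2)\to e_0$. The relative entropy is jointly lower semicontinuous, so $\mu_0\in\mathcal K$ and
\[
(1-s)(\Ent+J_k)(\mu_0)+se_0\leq(1-s)(\Ent+J_k)(\mu_*)+s\gamma.
\]
Since $\mu_*$ minimizes $\Ent+J_\infty$, we get $e_0\leq3\gamma$. For small $\e$ the constraint is therefore inactive at $\mu:=\mu_\e$. Pinsker's inequality gives $\|\mu-\mu_*\|\leq C\sqrt\gamma$, which is (ii).

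\textbf{Step 3: The Euler-Lagrange equation.} We argue as in \cite{Ber13}. Let $\nu=\nu_1^{1-s}\nu_2^s=e^b\omega^n$, a smooth positive volume form on $Y$. Let $\varphi\in\cE^1(Y,\eta)$ solve $\mathrm{MA}_\eta(\varphi)=\mu$. We have $\mathrm E^*_\eta(\lambda)\geq\mathrm E_\eta(\varphi)-\int\varphi\,d\lambda$, with equality at $\lambda=\mu$. So $\mu$ minimizes the convex functional
\[
\mathcal H(\lambda)=\Ent(\lambda|\nu)+\e^{-1}\Big(\mathrm E^*_{\eta'}(\lambda)+\int\varphi\,d\lambda\Big)
\]
under the constraint. As the constraint is inactive, $\mu$ minimizes $\mathcal H$ among all measures of finite entropy.

The function $\varphi$ has zero Lelong numbers, so $e^{-\varphi/\e}\in L^2$. Hence there is a bounded solution $\varphi'$ of $\mathrm{MA}_{\eta'}(\varphi')=e^{(\varphi'-\varphi)/\e}\nu=:\mu'$ \cite{BEGZ}. Now $\mathcal H(\lambda)\geq\Ent(\lambda|\mu')+\e^{-1}\mathrm E_{\eta'}(\varphi')$, with equality at $\lambda=\mu'$. Therefore $\mu=\mu'$.

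By \cite{Kol}, $\varphi$ is bounded as well. The logarithm of the common density is thus a difference of bounded quasi-psh functions. By \cite[Appendix B]{BBEGZ}, $\varphi$ and $\varphi'$ have bounded Laplacians. By \cite{LLZ} and Schauder theory they are smooth. We get (i) with $F=(\varphi'-\varphi)/\e$ and $u=\psi_k+\varphi+\mathrm{const}$.

\textbf{Step 4: The function $b$.} With $f=\log(\eta^n/\omega^n)$ we have
\[
b=(1-s)\log(1+\e e^f)+s\log(e^{-\beta}+\e e^f).
\]
On $\Omega$, Proposition \ref{fuj}(ii) gives $f\leq C_k-nN_0\psi$ and $dd^cf=\Ric(\omega)-\Ric(\eta)\geq-C_ke^{-N_0\psi}\omega$. By convexity of $\log(e^x+e^y)$,
\[
dd^cb\geq-c_1s\,dd^c\beta+c_2\,dd^cf,
\]
where $0\leq c_1,c_2\leq1$, and $c_2\to0$ locally uniformly on $\Omega$ as $\e\to0$. For small $\e$ we then have $C_kc_2\leq e^{-\psi}$ and $\e e^f\leq e^{-nN_0\psi}$. Also $b\to-s\beta$ in $C^\infty_{\rm loc}(\Omega)$ as $\e\to0$. This gives (iii).
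\end{proof}

\subsection{Weighted estimates}
The estimates below hold for all but finitely many terms of the sequence, with constants depending on $\Lambda$ and the background data. Set
\[
v=u+\e F,\qquad r=\Big(\int g^n\Big/\int h^n\Big)^{1/n},\qquad D=\e^{-1}(\tr_hg-nr).
\]
The numbers $\int\eta_k^{n-j}\wedge\kappa^j$ are bounded independently of $k$, so $n(1-r)/\e=-(1-s)\bar S_k+O(\e)$. The inequality of arithmetic and geometric means gives $D\geq0$ and $\tr_gh\geq n/r$. Hence
\begin{equation}\label{subsup}
\Delta_gF+(1-s)\tr_g\kappa\geq-C,\qquad\Delta_hF+(1-s)\tr_h\kappa=\frac{n(1-r)}\e-D.
\end{equation}
Integrating the second relation over $Y_k$ gives
\begin{equation}\label{D}
\int D\,d\mu\leq C\e.
\end{equation}

\begin{lemma}\label{C0}
We have $(1-\delta)\psi-C\leq u,v\leq C$ and $|F|\leq C|\psi|$.
\end{lemma}

\begin{proof}
Since $\mu\to\mu_*$ in total variation and $b\to0$ locally, for each $\gamma>0$ there is $L=L(\gamma,\Lambda)$ such that eventually $\mu(\{|u|+|F|>L\})\leq\gamma$. In particular the quasi-psh function $v$ is bounded on a set of definite volume, so $\sup v\leq C$. For $A$ large consider
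\[
f_1=(1-2\delta)\psi-u,\quad f_2=F+A(\psi-u),\quad f_3=(1-2\delta)\psi-v,\quad f_4=-F+A(\psi-v).
\]
These functions tend to $-\infty$ along $Z$, by Proposition \ref{fuj}(i). Let $\hat g=g$ for the first two and $\hat g=h$ for the last two. By \eqref{subsup}, each satisfies $\Delta_{\hat g}f\geq c\tr_{\hat g}\omega-C$ with $c>0$. The same is true of $f_i+t_0\psi$, for a small fixed $t_0\leq\delta$.

Let $f$ be one of these eight functions, and let $0<t\leq c$. Choose $\gamma$ with $tn(2\gamma)^{-1/n}\geq C$, and then $L>0$ with $\mu(\{f>L\})\leq\gamma$. Let $y$ be the continuous $\omega$-psh solution of
\[
(\omega+dd^cy)^n=\gamma^{-1}\id_{\{f>L\}}\mu+c'\omega^n,\qquad\sup y=0,
\]
where $c'\in[0,1]$ adjusts the mass. On $\{f>L\}\Subset\Omega$, the mixed Monge-Amp\`ere inequality gives $\Delta_{\hat g}y\geq n(2\gamma)^{-1/n}-\tr_{\hat g}\omega$ weakly. So $f+ty$ is subharmonic there, and
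\begin{equation}\label{aux}
f\leq L-ty\quad\text{on }\Omega.
\end{equation}

Taking $f=f_i$ and $t$ small, Skoda's theorem bounds $\int e^{pf_i}\omega^n$ for any given $p$. Now take $f=f_i+t_0\psi$. On $\{f>0\}$ we have $|\psi|\leq f_i/t_0$, so $e^{F+b}\leq e^{f_2+C|\psi|}\leq e^{f_2+Cf_i/t_0}$. The density in the equation for $y$ is then bounded in $L^2$, and $y\geq-C$ by \cite{Kol}. Thus \eqref{aux} gives $f_i\leq C+\delta|\psi|$, and the lemma follows.
\end{proof}

The next lemma adapts the integral estimate of \cite{CC}. Here it is essential that $N_0$ does not depend on $k$.

\begin{lemma}\label{W2p}
For $K\Subset\Omega$ and $p\geq2$ we have $\int_K(\tr_\omega h)^p(1+D)\,\omega^n\leq C_{p,K}$.
\end{lemma}

\begin{proof}
Set $w=\tr_\omega h$, $\tau=\tr_h\omega$ and $B=F+A(v-\psi)$. For $A$ large, Lemma \ref{C0} and \eqref{subsup} give $B\geq|\psi|-C$ and $\Delta_hB\leq C-\tau-D$. For a large constant $\alpha\geq p$ set
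\[
q=\log w-\alpha B,\qquad R=F+b-\alpha B.
\]
Constants may now depend on $p$ and $\alpha$. We have $R\leq C$ and $e^{pq}w^{-1}\mu=e^{(p-1)q+R}\omega^n$. The Aubin-Yau inequality gives
\[
\tau+D\leq\Delta_hq-w^{-1}\Delta_\omega(F+b)+C.
\]
Since $\Delta_\omega(v-\psi)\leq w$, Proposition \ref{sys}(iii) gives
\[
-\Delta_\omega(F+b)=\frac{\Delta_\omega R-\alpha\Delta_\omega b+\alpha A\Delta_\omega(v-\psi)}{\alpha-1}\leq\frac{\Delta_\omega R}{\alpha-1}+2e^{-C_0\psi}+2Aw,
\]
with $C_0$ independent of $\alpha$. For $\chi\in C_c^\infty(\Omega)$, integration by parts and $|\partial f|_\omega^2\leq w|\partial f|_h^2$ give
\begin{align*}
\int\chi^2e^{pq}\Delta_hq\,d\mu&\leq\int e^{pq}\big(-(p-1)\chi^2|\partial q|^2_h+|\partial\chi|_h^2\big)\,d\mu,\\
\int\chi^2e^{(p-1)q+R}\Delta_\omega R\;\omega^n&\leq\frac14\int e^{(p-1)q+R}\,\big|(p-1)\chi\,\partial q+2\partial\chi\big|^2_\omega\,\omega^n\\
&\leq\int e^{pq}\Big(\frac{(p-1)^2}2\chi^2|\partial q|_h^2+2|\partial\chi|_h^2\Big)\,d\mu.
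\end{align*}
When these inequalities are combined, the terms in $|\partial q|^2_h$ have a non-positive sum, because $\alpha\geq p$. Also $e^{-C_0\psi-\alpha B}\leq C$ for $\alpha\geq C_0$. Therefore
\[
\int\chi^2e^{pq}(\tau+D)\,d\mu\leq C\int\chi^2\big(e^{pq}+e^{(p-1)q}\big)\,d\mu+3\int e^{pq}|\partial\chi|_h^2\,d\mu.
\]

By Proposition \ref{fuj}(ii), $e^q=O(e^{(\alpha-N_0)\psi})$ for each term of the sequence. Let $\chi$ run through cut-offs $\chi_0(\ell+j)$ increasing to $1$, so that $|\partial\chi|_h^2\leq C\tau e^{-2\ell}$. We have $\tau\in L^1(\mu)$, and $e^{pq-2\ell}$ is bounded once $\alpha$ exceeds a uniform constant. So the last integral tends to $0$, and we may take $\chi=1$.

Finally $\tau^{n-1}\geq w\,\omega^n/h^n\geq\frac12e^{q-R}\geq ce^q$. Since $\mu$ is a probability measure, Young's inequality gives $\int e^{pq}(1+D)\,d\mu\leq C$. The functions $B$, $F$ and $b$ are uniformly bounded on $K$, so the lemma follows.
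\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem \ref{regq}]
We index the sequence by $j$ and pass to subsequences freely.

\textbf{Step 1: Convergence of the metrics.} By Lemmas \ref{C0} and \ref{W2p}, the functions $v_j$ are bounded in $W^{2,p}_{\rm loc}(\Omega)$ for every $p$, and $u_j-v_j\to0$ locally uniformly. Their common limit is $\theta$-psh, with supremum $0$ and Monge-Amp\`ere measure $\mu_*$. It is therefore $u_*$, and the two pointwise bounds follow.

Fix a coordinate ball $B\Subset\Omega$. Write $h=\theta_{u_*}$, $\Psi_j=\log\det h_j$ and $\Psi=\log\det h$. The $\Psi_j$ are uniformly bounded and converge to $\Psi$ in $L^1(B)$. The matrices $h_j$ and $h_j^{-1}$ are bounded in every $L^p(B)$. By weak convergence, the non-negative function $\tr_hh_j-n(\det h_j/\det h)^{1/n}$ has integral tending to $0$. Thus $h_j\to h$ in measure, and $h_j^{\pm1}\to h^{\pm1}$ in every $L^p(B)$.

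\textbf{Step 2: The Ricci curvature.} We have $\Ric(h_j)=\e^{-1}(g_j-h_j)+o(1)$ uniformly on $B$. Taking traces and using \eqref{D}, we get $\Delta_{h_j}\Psi_j\to-\bar S$ in $L^1(B)$.

The eigenvalues $\lambda_i$ of $g_j$ relative to $rh_j$ have product $1$, so $\e D=r\sum(\lambda_i-1-\log\lambda_i)$. Hence
\[
\sum_i(\min(\lambda_i,2)-1)^2+\sum_i(\lambda_i-2)_+\leq C\e D.
\]
Let $T_j\leq\Ric(h_j)$ be the form obtained by replacing $\lambda_i$ with $\min(\lambda_i,2)$ in $g_j$. By \eqref{D}, $\int_B|T_j|^2_{h_j}\leq C$. By \eqref{D} and Lemma \ref{W2p},
\[
\int_B|\Ric(h_j)-T_j|\leq C\Big(\int_B(\tr_\omega h_j)^2D\Big)^{1/2}\Big(\int_BD\Big)^{1/2}\to0.
\]
So $T_j\to-dd^c\Psi$ weakly in $L^q(B)$ for $1<q<2$.

\textbf{Step 3: Comparison with a linear equation.} Let $P_j$ solve $\Delta_{h_j}P_j=-\bar S$ in $B$, with $P_j=\Psi_j$ on $\partial B$. The $h_j$ have uniformly bounded potentials, so the maximum principle bounds $P_j$ uniformly. Integration by parts gives $\int_B|\partial(P_j-\Psi_j)|^2_{h_j}h_j^n\to0$, so $P_j\to\Psi$ in $L^1$. For a cut-off function $\chi$,
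\begin{align*}
\int\chi^4\big(|dd^cP_j|_{h_j}^2-\bar S^2\big)h_j^n&=-n(n-1)\int P_j\,dd^c\chi^4\wedge dd^cP_j\wedge h_j^{n-2}\\
&\leq C\int\chi^2(\tr_{h_j}\omega)\,|dd^cP_j|_{h_j}h_j^n.
\end{align*}
Thus $|dd^cP_j|_{h_j}$ is bounded in $L^2_{\rm loc}$, and $P_j$ is bounded in $W^{2,q}_{\rm loc}$ for $q<2$. By Rellich's theorem and the Gagliardo-Nirenberg inequality, $\partial P_j\to\partial\Psi$ in $L^q_{\rm loc}$ for $q<4$. In the limit, $\Delta_h\Psi=-\bar S$ almost everywhere. Moreover $S_j:=T_j+dd^cP_j\to0$ weakly in $L^{5/3}_{\rm loc}$.

\textbf{Step 4: The gradient estimate.} We drop the index $j$ and take norms with respect to $h_j$. As in \cite{CC}, set $Q=e^{P/2}|\partial P|^2$. In a unitary frame let $I=|P_{ik}+\frac12P_iP_k|^2+|P_{i\bar k}|^2$. Since $\Ric\geq S-dd^cP$, Bochner's formula gives
\[
\Delta Q\geq e^{P/2}\big(I+S_{i\bar k}P_{\bar i}P_k\big)-\tfrac12\bar SQ,\qquad\text{while}\qquad|\partial Q|^2\leq2e^{P/2}QI.
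\]
Therefore $N=(1+Q)^{1/2}$ satisfies
\[
\Delta N\geq-CN+\frac{e^{P/2}}{2N}S_{i\bar k}P_{\bar i}P_k.
\]

For $m\geq3/4$ and $L\geq1$, let $M=N^{3/4}\min(N,L)^{m-3/4}$. We multiply the last inequality by $\chi^2M^2/N$ and integrate against $h_j^n$. The coefficient of $S_j$ is then $O(N^{3/2}\tr_{h_j}\omega)$. It converges in measure and is bounded in $L^q$ for $q<8/3$, so it converges in $L^{5/2}$. The term containing $S_j$ therefore tends to $0$, and
\[
\int|\partial(\chi M)|^2h_j^n\leq Cm^2\int(\chi^2+|\partial\chi|^2)M^2h_j^n+o(1).
\]
Since $h_j^{\pm1}$ is bounded in every $L^p$, the H\"older and Sobolev inequalities give exponents $2<q_2<q_1<3$, depending only on $n$, such that
\[
\|\chi M\|_{L^{q_1}}\leq Cm\|\chi\|_{C^1}\|M\|_{L^{q_2}(\operatorname{supp}\chi)}+o(1).
\]

We let $j\to\infty$ using Step 3, and then $L\to\infty$. This gives the same inequality, without the error term, for $M=N_\infty^m$, where $N_\infty=(1+e^{\Psi/2}|\partial\Psi|_h^2)^{1/2}$. Moser iteration bounds $N_\infty$ locally.

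Thus $\Psi\in W^{1,p}_{\rm loc}$ and $u_*\in W^{2,p}_{\rm loc}$ for every $p$. By \cite{LLZ}, $u_*\in C^{2,1/2}_{\rm loc}$. Elliptic regularity for the pair $\det h=e^\Psi$, $\Delta_h\Psi=-\bar S$ now shows that $u_*$ is smooth. All the bounds obtained depend only on $\Lambda$, $B$ and the background data.
\end{proof}

\section{The equality case}

Let $u_0,u_1$ be minimizers with supremum $0$, and let $p=P_\theta(u_0,u_1)$. By Theorem \ref{main}(i), every $u_t$ is a minimizer and $\Ent(u_t)$ is bounded. Since $p\leq u_t\leq V_\theta$, the estimates of Theorem \ref{regq} hold uniformly in $t$. In particular, on $\Omega\times(0,1)$ the functions
\[
\rho:=\psi-u_t,\qquad F:=\log(\theta_{u_t}^n/\omega^n)
\]
satisfy $\psi\leq\rho\leq\delta\psi+C$ and $|F|\leq C|\psi|$.

\subsection{The second variation}

\begin{lemma}
The function $U(x,t)=u_t(x)$ is smooth on $\Omega\times(0,1)$.
\end{lemma}

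\begin{proof}
It is locally bounded and convex in $t$, hence locally Lipschitz in $t$. The metrics $\theta_{u_t}$ and $\theta_{u_{t'}}$ have the same constant scalar curvature. Linearizing along the segment between them, we see that $u_t-u_{t'}$ solves a homogeneous linear elliptic equation of order four. Its coefficients and its ellipticity are controlled locally uniformly. By interior estimates, $t\mapsto u_t$ is locally Lipschitz with values in $C^m_{\rm loc}(\Omega)$ for every $m$.

By mollification, the homogeneous Monge-Amp\`ere equation now reads $\ddot u_t=|\partial\dot u_t|^2_{\theta_{u_t}}$ in the sense of distributions. Smoothness in $t$ follows by induction.
\end{proof}

Write $t=z+\bar z$, with $z$ taken modulo $2\pi i$, and let $\Xi=\theta+dd^cU$ on the product. The kernel of $\Xi$ is spanned by $W=\partial_z+\xi_t$, where $\xi_t=-\nabla^{1,0}\dot u_t$. Let $d\nu=\theta_{u_t}^n\,dt$. For a $(1,1)$-form $T$ independent of $\operatorname{Im}z$, define the function $T_W$ by identifying $T\wedge\Xi^n$ with $T_W\,d\nu$. Thus $T_W=T_{A\bar B}W^A\overline{W^B}$.

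Set $\cL f=(dd^cf)_W$. As $\Xi$ is closed, $\cL$ is symmetric with respect to $\nu$, and $\cL\zeta=\zeta''$ for functions $\zeta$ of $t$. We recall the classical local identities \cite{BeBu}
\begin{equation}\label{BB}
\overline W\xi^i=0,\qquad(\kappa+dd^cF)_W=|\bar\partial\xi_t|^2.
\end{equation}
The first says that the leaves of $\ker\Xi$ are complex curves. The second follows by applying $\overline W$ to $W\log\det\theta_{u_t}=-\partial_i\xi^i$.

Fix $0\leq\zeta\in C_c^\infty(0,1)$. Let $\Gamma$ be a smooth convex function, constant on $(-\infty,-2]$ and equal to the identity on $[-1,\infty)$. Set $\Gamma_R(x)=R\,\Gamma(x/R)$. Suppose that $f$ is smooth, that $|f|\leq C|\psi|$, and that $f\to-\infty$ along $Z$ uniformly in $t$. Then $\Gamma_R(f)$ is constant near $Z$, so
\begin{equation}\label{green}
\int\zeta\big(\Gamma_R'(f)\cL f+\Gamma_R''(f)|Wf|^2\big)\,d\nu=\int\zeta''\,\Gamma_R(f)\,d\nu\ \longrightarrow\ \int\zeta''f\,d\nu
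\end{equation}
as $R\to\infty$. Since $\cL\rho=(\theta_\psi)_W\geq0$, this shows that $\int\zeta\,(\theta_\psi)_W\,d\nu<\infty$.

\begin{lemma}\label{ddE}
Let $T$ be $\theta_\psi$ or a K\"ahler form on $X$. Then $\int\zeta\,T_W\,d\nu=\int_0^1\zeta''E_T(u_t)\,dt$.
\end{lemma}

\begin{proof}
On compact subintervals of $(0,1)$, convexity gives $|u_{t'}-u_t|\leq C|t'-t|(V_\theta-p)$. By \eqref{roof}, $p$ has finite entropy. So \eqref{fund} and Lemma \ref{tail} bound $\int(V_\theta-p)\,T\wedge\theta_{u_t}^{n-1}$ uniformly in $t$. By \eqref{conc}, applied with $t'$ on both sides of $t$, the function $E_T(u_t)$ is locally Lipschitz, with derivative $n\int\dot u_t\,T\wedge\theta_{u_t}^{n-1}$ almost everywhere.

Let $\Theta=T\wedge\Xi^{n-1}$. The form $\Xi-d\dot u\wedge d^ct$ does not involve $d\operatorname{Im}z$, so $T\wedge\Xi^n=n\,d\dot u\wedge d^ct\wedge\Theta$. Let $\chi=\Gamma_R'(\rho)$, and let $\gamma$ be smooth and bounded, with $\gamma(0)=0$ and $0\leq\gamma'\leq1$. By Stokes' theorem,
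\begin{equation}\label{stokes}
\int\zeta\chi\,\gamma'(\dot u)\,T\wedge\Xi^n=-n\int\gamma(\dot u)\,(\chi\,d\zeta+\zeta\,d\chi)\wedge d^ct\wedge\Theta.
\end{equation}

Since $dd^c\rho\geq-\Xi$, we have $d\chi\wedge d^c\chi\leq\frac CR(dd^c\Gamma_R(\rho)+\Xi)$. The mass of $T\wedge\theta_{u_t}^{n-1}$ does not depend on $t$. Hence
\[
\int\zeta\,d\chi\wedge d^c\chi\wedge\Theta\leq C\int_0^1\zeta''\int_X\Gamma(\rho/R)\,T\wedge\theta_{u_t}^{n-1}\,dt+\frac CR\int\zeta\,T_W\,d\nu.
\]
This tends to $0$ as $R\to\infty$, by dominated convergence. By the Cauchy-Schwarz inequality, the term in $d\chi$ disappears from \eqref{stokes} in the limit. We conclude by letting $\gamma'$ increase to $1$.
\end{proof}

\begin{prop}\label{hol}
The vector field $\xi=\xi_t$ is holomorphic on $\Omega$ and independent of $t$. Moreover
\begin{equation}\label{flux}
\lim_{R\to\infty}\int\zeta\,\Gamma_R''(\rho)\,|W\rho|^2\,d\nu=0.
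\end{equation}
\end{prop}

\begin{proof}
Since $E(u_t)$ is affine, Lemmas \ref{Epsi} and \ref{ddE} give
\[
\int\zeta''\rho\,d\nu=\int_0^1\zeta''E_{\theta_\psi}(u_t)\,dt=\int\zeta\,\cL\rho\,d\nu.
\]
Together with \eqref{green} for $f=\rho$, this proves \eqref{flux}.

Now let $f=F+A\rho$, with $A$ so large that $A\theta_\psi\geq\kappa$ and $f\to-\infty$ along $Z$. By \eqref{BB}, $\cL f=|\bar\partial\xi_t|^2+A\cL\rho-\kappa_W\geq0$. So \eqref{green} gives $\int\zeta\cL f\,d\nu\leq\int\zeta''f\,d\nu$. The terms in $\rho$ cancel, and Lemma \ref{ddE} yields
\[
\int\zeta\,|\bar\partial\xi_t|^2\,d\nu\leq\int_0^1\zeta''\big(\Ent(u_t)+E_\kappa(u_t)\big)\,dt=\int_0^1\zeta''\cM(u_t)\,dt=0.
\]
Thus $\xi_t$ is holomorphic. The first identity in \eqref{BB} then gives $\partial_t\xi_t=0$.
\end{proof}

\subsection{Integrating the vector field}
The field $\xi$ need not be complete on $\Omega$, as the blow-up of $\mathbb P^2$ shows. We use \eqref{flux} to prove that almost every complex trajectory avoids $Z$ for a definite time.

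\begin{proof}[Proof of Theorem \ref{main}(ii) and Corollary \ref{uniq}]
\textbf{Step 1: Growth of $\xi$.} We have $a|\xi|^2_\omega\leq\cL\rho$ and $F\geq C\psi$, so $\int_\Omega|\xi|_\omega^2e^{C\psi}\omega^n<\infty$. The mean value inequality on balls of radius $ce^\ell$ gives $|\xi|_\omega\leq e^{-C\psi}$. Hence $\xi$ is meromorphic on $X$. Moreover, for some $C_1$, the complex trajectory through any $y\in\Omega$ exists in $\Omega$ for times $|z|<e^{C_1\psi(y)}$.

Let $\Phi_z$ be the complex flow. Let $r(x)$ be the radius of the largest disc centered at $0$ on which $z\mapsto\Phi_z(x)$ is defined with values in $\Omega$. The map $\Phi_z$ is injective on the open set $\{r>|z|\}$. Since $\Xi$ is closed and $W$ spans its kernel, on this set we have
\begin{equation}\label{iso}
\Phi_z^*\theta_{u_{t+2\operatorname{Re}z}}=\theta_{u_t}
\end{equation}
whenever both times lie in $(0,1)$. By continuity the same holds when they lie in $[0,1]$.

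\textbf{Step 2: $r\geq1/8$ almost everywhere.} Set $\rho_x(z)=\rho(\Phi_z(x),\frac12+2\operatorname{Re}z)$ and
\[
I_R(x)=\int_{|z|<\min(r(x),1/8)}\Gamma_R''(\rho_x)\,|\nabla\rho_x|^2.
\]
By \eqref{iso}, and by \eqref{flux} with $\zeta\geq1$ on $[\frac14,\frac34]$, we have $\int I_R\,\theta_{u_{1/2}}^n\to0$.

Suppose $r(x)<1/8$. There is a point $z_*$ with $|z_*|=r(x)$ across which the trajectory does not continue in $\Omega$. By Step 1, $e^{C_1\psi(\Phi_z(x))}\leq|z-z_*|$. Therefore $\rho_x(z)\leq c\log|z-z_*|+C$ with $c>0$.

Let $\beta_R$ be a primitive of $(\Gamma_R'')^{1/2}$. It increases by $c'\sqrt R$ across $[-2R,-R]$. Consider a segment from $z_*$ to a point of the disc $\{|z|\leq r(x)/2\}$. For large $R$ we have $\rho_x\geq-R$ at its far end, and $\rho_x\leq-2R$ at distance $e^{-CR}$ from $z_*$. If $s$ denotes the distance to $z_*$, the Cauchy-Schwarz inequality gives
\[
\int|\partial_s\beta_R(\rho_x)|^2\,s\,ds\geq\frac{c'^2R}{CR}.
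\]
The directions of these segments fill an angle $\pi/3$, so $\liminf_RI_R(x)>0$. By Fatou's lemma, such points $x$ form a null set.

\textbf{Step 3: Meromorphic extension.} The open set $O=\{r>1/10\}$ has full measure in $\Omega$. Let $B\subset\Omega$ be a coordinate ball. By Hartogs' lemma, applied to Taylor coefficients in $z$, the envelope of holomorphy of
\[
\{(x,z):x\in B,\ |z|<\min(r(x),1/10)\}
\]
is $B\times\{|z|<1/10\}$. By Ivashkovich's theorem \cite{Iva}, a meromorphic map from a domain in a Stein manifold to a compact K\"ahler manifold extends meromorphically to the envelope of holomorphy. So for each real $z\in(0,1/10)$, the map $\Phi_z|_O$ extends to a meromorphic map $\Phi_z:\Omega\dashrightarrow X$.

Off a proper analytic subset of $\Omega$, this map is holomorphic with values in $\Omega$, and \eqref{iso} holds there because $O$ is dense. On that set the function
\[
\varphi=u_0+(\psi-u_{2z})\circ\Phi_z
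\]
satisfies $\theta_\varphi=\Phi_z^*\theta_\psi\geq a\,\Phi_z^*\omega$. It is bounded above, so it extends to a $\theta$-psh function on $X$. Non-pluripolar products have finite mass, and therefore
\[
\int(\omega+\Phi_z^*\omega)^n\leq\int_X(\omega+a^{-1}\theta_\varphi)^n<\infty.
\]
The graph of $\Phi_z$ in $\Omega\times X$ thus has finite volume. By Bishop's theorem \cite{Bis}, its closure in $X\times X$ is analytic. So $\Phi_z$ is a meromorphic self-map of $X$. It is injective on an open set of full measure, hence bimeromorphic.

The map $\Phi_{1/12}$ is the time $1/6$ flow of $\operatorname{Re}\xi$. Let $G$ be its sixth iterate. Applying \eqref{iso} with $t=0,\frac16,\dots,\frac56$ gives $G^*\theta_{u_1}=\theta_{u_0}$ on a Zariski open set. This proves Theorem \ref{main}(ii).

If $\xi\neq0$, the maps $\Phi_z$ form an uncountable family of bimeromorphic maps. Under the assumption of Corollary \ref{uniq} we must therefore have $\xi=0$, and $\theta_{u_0}=\theta_{u_1}$ on $\Omega$. Then $u_0$ and $u_1$ have the same Monge-Amp\`ere measure, so they differ by a constant.
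\end{proof}

\begin{thebibliography}{99}
\bibitem{BeBu} E. Bedford, D. Burns, \emph{Holomorphic mapping of annuli in $\mathbb C^n$ and the associated extremal function}, Ann. Sc. Norm. Super. Pisa 6 (1979).
\bibitem{Ber13} R. Berman, \emph{A thermodynamical formalism for Monge-Amp\`ere equations, Moser-Trudinger inequalities and K\"ahler-Einstein metrics}, Adv. Math. 248 (2013).
\bibitem{Ber19} R. Berman, \emph{On the strict convexity of the K-energy}, Pure Appl. Math. Q. 15 (2019).
\bibitem{BB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{BBGZ} R. Berman, S. Boucksom, V. Guedj, A. Zeriahi, \emph{A variational approach to complex Monge-Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).
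\bibitem{BDL17} R. Berman, T. Darvas, C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).
\bibitem{BDL20} R. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{BD} R. Berman, J.-P. Demailly, \emph{Regularity of plurisubharmonic upper envelopes in big cohomology classes}, Progr. Math. 296 (2012).
\bibitem{Bis} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).
\bibitem{Bou} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
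\bibitem{BJ} S. Boucksom, M. Jonsson, \emph{Measures of finite energy in pluripotential theory: a synthetic approach}, arXiv:2307.01697.
\bibitem{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (I), (II)}, J. Amer. Math. Soc. 34 (2021).
\bibitem{DDL1} T. Darvas, E. Di Nezza, C. H. Lu, \emph{On the singularity type of full mass currents in big cohomology classes}, Compos. Math. 154 (2018).
\bibitem{DDL3} T. Darvas, E. Di Nezza, C. H. Lu, \emph{$L^1$ metric geometry of big cohomology classes}, Ann. Inst. Fourier 68 (2018).
\bibitem{DDL6} T. Darvas, E. Di Nezza, C. H. Lu, \emph{Relative pluripotential theory on compact K\"ahler manifolds}, arXiv:2303.11584.
\bibitem{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint (2025).
\bibitem{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
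\bibitem{DDG} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej, A. Zeriahi, \emph{H\"older continuous solutions to Monge-Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014).
\bibitem{DNL} E. Di Nezza, C. H. Lu, \emph{Geodesic distance and Monge-Amp\`ere measures on contact sets}, Anal. Math. 48 (2022).
\bibitem{DTT} E. Di Nezza, S. Trapani, A. Trusiani, \emph{Convexity of the Mabuchi functional in big cohomology classes}, arXiv:2410.08984.
\bibitem{GKK} D. Greb, S. Kebekus, S. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov-Sommese vanishing on log canonical varieties}, Compos. Math. 146 (2010).
\bibitem{GM} R. Guyett, R. McGowan, \emph{Regularity of solutions to complex Monge-Amp\`ere equations in big classes}, arXiv:2611.23094.
\bibitem{Iva} S. Ivashkovich, \emph{The Hartogs-type extension theorem for meromorphic maps into compact K\"ahler manifolds}, Invent. Math. 109 (1992).
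\bibitem{Kol} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem{LLZ} C. Li, J. Li, X. Zhang, \emph{A $C^{2,\alpha}$ estimate of the complex Monge-Amp\`ere equation}, J. Funct. Anal. 275 (2018).
\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou, \emph{A solution to Berndtsson's problem and uniqueness of twisted KE currents}, arXiv:2609.18141.
\bibitem{Liu} Y. Liu, \emph{Existence of singular cscK metrics on klt varieties}, arXiv:2611.40313.
\bibitem{Tos} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem{Tru1} A. Trusiani, \emph{A solution to the Yau-Tian-Donaldson Conjecture through Special Fujita Approximations}, arXiv:2605.30063.
\bibitem{Tru2} A. Trusiani, \emph{On the transcendental Yau-Tian-Donaldson Conjecture}, arXiv:2609.31089.
\bibitem{Wlo} J. W\l odarczyk, \emph{Resolution of singularities of analytic spaces}, Proceedings of the G\"okova Geometry-Topology Conference 2008.
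\end{thebibliography}
\end{document}
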